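# Approximating the Universal $\ell^p$-Metrics on Merge Trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $p$-presentation distance of Cardona, Curry, Lam and Lesnick [6] is the largest $\ell^p$-stable metric on merge trees, and it is NP-hard to compute. We determine, up to lower-order terms, how well it can be approximated for $p=1$. On trees with $n$ leaves, we achieve the ratio $2^{O(\sqrt{\log n\log\log n})}$ in polynomial time, and we rule out the ratio $2^{c\sqrt{\log n}}$, for some $c>0$, unless NP has quasi-polynomial-time algorithms. For each $p\in(1,\infty)$, we show that the best ratio lies between two powers of $n$, unless $\mathrm P=\mathrm{NP}$. Both bounds for $p=1$ also hold for the unit-cost edit distance between unordered trees.

## 1 Introduction

### 1.1 Overview

The *merge tree* $M_f$ of a real-valued function $f$ records when components of the sublevel sets of $f$ appear and when they join. It retains more information than the degree-0 barcode $\mathcal B(M_f)$. To use this information in data analysis, one needs a metric that tolerates noise, separates trees as well as possible, and can be computed.

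Cardona, Curry, Lam and Lesnick [6] met the first two requirements. Building on [5], they defined the *$p$-presentation distance* $d_I^p$ for $p\in[1,\infty]$. For $p=\infty$ it is the interleaving distance of [12]. For small $p$ it is the counterpart of the Wasserstein distance $d_{\mathcal W}^p$ commonly used on barcodes.

**Theorem 1.1** (Stability and universality [6]). *Let $p\in[1,\infty]$.*

*(i) $d_I^p$ is the largest metric $d$ on merge trees with $d(M_f,M_g)\le\|f-g\|_p$ for all monotone cellular functions $f,g$ on a common complex.*

*(ii) $d_{\mathcal W}^p(\mathcal B(M),\mathcal B(N))\le d_I^p(M,N)$ for all merge trees $M,N$.*

The third requirement was left as a question in [6]. Bjerkevik and Botnan [4] later proved that exact computation is NP-hard for every finite $p$, so the question becomes one of approximation. To our knowledge, no approximation algorithm was known for finite $p$, and no constant ratio had been excluded.

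We give nearly matching upper and lower bounds. Throughout, $n$ is the total number of leaves of the two merge trees, and logarithms are to base 2. To *approximate $d$ within $\rho$* is to return a number in $[d,\rho d]$.

**Theorem 1.2** (Approximability for $p=1$).

*(i) A deterministic polynomial-time algorithm approximates $d_I^1$ within $2^{O(\sqrt{\log n\log\log n})}$.*

*(ii) Approximating $d_I^1$ within any constant is NP-hard. Moreover, there is $c>0$ such that no polynomial-time algorithm approximates $d_I^1$ within $2^{c\sqrt{\log n}}$, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(m^{O(\log m)})$.*

Unless that inclusion holds, the optimal ratio is therefore $2^{(\log n)^{1/2+o(1)}}$. This is smaller than every power of $n$ and larger than every power of $\log n$. No other finite exponent behaves so well.

**Theorem 1.3** (Approximability for $p>1$). *There is an absolute constant $c>0$ such that for each fixed $p\in(1,\infty)$,*

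*(i) a deterministic polynomial-time algorithm approximates $d_I^p$ within $n^{1-1/p+o(1)}$;*

*(ii) approximating $d_I^p$ within $n^{c(p-1)/p^2}$ is NP-hard.*

The proof of Theorem 1.2 begins by showing that $d_I^1$ is, up to a factor of 3, an edit distance between unordered trees. Our algorithm works for arbitrary labelled trees, while our hard instances are merge trees. We thus obtain the same answer for a much older problem.

**Theorem 1.4** (Unordered tree edit distance). *Both parts of Theorem 1.2 hold for the unit-cost edit distance between rooted, labelled, unordered trees with $n$ nodes in total.*

The algorithm rests on a cancellation law: adding the same forest to both inputs does not change their distance. This lets us match the large subtrees and compare the small ones separately, without knowing which small subtrees an optimal solution would group together. The lower bound amplifies a constant gap $g$ by a constant factor, at the price of multiplying the size of the instance by a polynomial in $g$ and in the size of the original input.

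A factor $\sqrt{\log\log n}$ remains between the exponents in Theorem 1.2. We have not optimized the running time, and we do not treat $p=\infty$.

### 1.2 Other work on comparing trees

For the interleaving distance, Agarwal et al. [1] proved hardness of approximation below a factor of 3. They also gave an $O(\min\{n,\sqrt{rn}\})$-approximation, where $r$ is the ratio of the longest to the shortest edge. Farahbakhsh Touli and Wang [7] gave a fixed-parameter algorithm. Other distances on merge trees achieve polynomial running time by restricting the allowed matchings [16, 18].

Tree edit distance goes back to Tai [19]. For unordered trees it is NP-hard [21] and MAX SNP-hard [20]. Akutsu et al. [2] give the ratio $2h+2$ for trees of height $h$, and a polylogarithmic ratio for the complementary problem of maximizing a common subtree. The latter gives no guarantee for the distance. We know of no earlier subpolynomial ratio, and no earlier superconstant hardness, for the distance itself.

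Several of our tools have precedents. The proof of cancellation is the bijective subtraction familiar from the Garsia–Milne involution principle [9]. Heavy paths were used for ordered tree edit distance by Klein [11]. The balance of parameters behind our ratio is the one in Ostrovsky and Rabani's embedding of string edit distance [14]. Amplifying a gap by self-composition is a standard strategy; see, e.g., [10]. Subdividing an interpolation so that the order of cells is constant is used in [4, 17], and the two-tier trees of Section 5.2 have the shape of those in [1, 4]. Theorem 1.3(ii), and no other result here, uses the recent polynomial hardness of syndrome decoding [13].

## 2 Merge trees and presentations

We recall the definitions of [6], regarding generators as vertices and relations as edges. Graphs in presentations are finite and connected, and may have loops and parallel edges.

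**Definition 2.1** (Presentation). A real function $f$ on the cells of a graph $X$ is **monotone** if its value on each edge is at least its values on the endpoints. It defines a functor $M_f\colon\mathbb R\to\mathbf{Set}$ by $M_f(t)=\pi_0\{f\le t\}$. A **merge tree** is a functor $M$ isomorphic to some $M_f$, and $(X,f)$ is then a **presentation** of $M$.

An element of $M(t)$ is a **point of height $t$**. It is a **leaf** if it is not the image of a lower point. A merge tree with $k$ leaves has a presentation with $k$ vertices and $k-1$ edges [6]. Our algorithms receive such presentations, with rational values written in binary.

**Definition 2.2** ($p$-presentation distance). A **step** from $M$ to $N$ is a triple $(X,f,g)$ such that $(X,f)$ presents $M$ and $(X,g)$ presents $N$. Its **$p$-length** is $\|f-g\|_p$. A **chain** is a finite sequence of consecutive steps, and its $p$-length is the sum of theirs. The distance $d_I^p(M,N)$ is the infimum of the $p$-lengths of chains from $M$ to $N$.

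In particular, $d_I^p\le d_I^1$. Call a step **ordered** if the cells have a total order, with each edge after its endpoints, along which both $f$ and $g$ are nondecreasing.

**Lemma 2.3.** *Every chain can be replaced by a chain of ordered steps of the same $p$-length.*

*Proof.* Cut the segment from $f$ to $g$ at the finitely many parameters where two cell values cross. On the interior of each part, the weak order of the values is constant. Break ties by putting vertices first. ∎

## 3 Edit distance on forests

A **forest** is a finite labelled poset in which the ancestors of each node form a chain. A node counts as its own ancestor and descendant, and roots have depth 0. Every subset of a forest is a forest under the induced order. In a disjoint union $F\sqcup F'$, nodes of different summands are incomparable.

**Definition 3.1** (Edit distance). A **mapping** from $F$ to $G$ is a label-preserving order isomorphism from a subset of $F$ to a subset of $G$. We view it as a set of pairs. Its **cost** is the number of unmatched nodes in $F$ and $G$ together. The least cost of a mapping is denoted $d_E(F,G)$.

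The usual unit-cost edit distance also permits pairs with different labels, at cost 1 each [21]. It lies between $d_E/2$ and $d_E$, so it suffices to prove Theorem 1.4 for $d_E$.

Composing mappings gives the triangle inequality for $d_E$. Taking unions gives $d_E(F\sqcup F',G\sqcup G')\le d_E(F,G)+d_E(F',G')$.

### 3.1 Cancellation and truncation

**Lemma 3.2** (Cancellation). *For all forests $F,F',G,G'$,*
$$d_E(F,G)\le d_E(F\sqcup F',G\sqcup G')+d_E(F',G').$$

*Proof.* The right side is at least $d_E(F\sqcup F',G\sqcup F')$. So let $\mu$ be a mapping from $F\sqcup F'$ to $G\sqcup F'$. Starting at $x\in F$, apply $\mu$ repeatedly. Since $\mu$ is injective, these orbits are finite and disjoint. If the orbit of $x$ ends in $G$, call its last node $\nu(x)$. Otherwise it ends at a node of $F\sqcup F'$ outside the domain of $\mu$. The same reasoning applies to $\mu^{-1}$, starting from $G$. Hence the partial bijection $\nu$ leaves at most $\operatorname{cost}(\mu)$ nodes unmatched.

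Clearly $\nu$ preserves labels. If $x<x'$ are in its domain, then $\mu^k(x)<\mu^k(x')$ whenever both are defined. Comparable nodes lie in the same summand, so the two orbits reach $G$ simultaneously, and $\nu(x)<\nu(x')$. The same holds for $\nu^{-1}$. ∎

Write $T_x$ for the set of descendants of $x$, and call $|x|:=|T_x|$ the **size** of $x$. For an integer $s\ge1$, let $F^{\le s}$ and $F^{>s}$ consist of the nodes of size at most $s$ and greater than $s$. A pair **crosses $s$** if exactly one of its nodes has size greater than $s$.

**Lemma 3.3** (Truncation). *A mapping of cost $\Delta$ has at most $\Delta$ pairs that cross $s$. Consequently, discarding these pairs gives a mapping of cost at most $3\Delta$, and*
$$d_E(F^{\le s},G^{\le s})\le2\,d_E(F,G).$$

*Proof.* Let $(x,y)$ be a maximal crossing pair, say with $|x|>s\ge|y|$. Every crossing pair at or below $(x,y)$ uses a node of $T_x^{>s}$. A minimal node of $T_x^{>s}$ has at least $s$ proper descendants, none of them in $T_x^{>s}$. Hence
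$$|T_x^{>s}|\le|x|-s\le|x|-|y|.$$
Matched nodes of $T_x$ have their partners in $T_y$, so $T_x$ has at least $|x|-|y|$ unmatched nodes. Distinct maximal crossing pairs have disjoint subtrees, and summing proves the first claim. For the last claim, note that each discarded pair contains only one node of size at most $s$. ∎

### 3.2 Comparison with the 1-presentation distance

A tree is **graded** if its labels are integers and each child has label one less than its parent. Let $M,N$ have presentations with integer values, all at most some integer $t_*$. Define
$$\mathcal F(M)=\bigsqcup_{t\in\mathbb Z,\ t\le t_*}M(t),$$
labelled by height, with parents given by the structure maps of $M$. This is a graded tree.

Every graded tree arises in this way: use the tree itself as a presentation, giving each vertex its label and each edge the label of its upper end. The value $d_E(\mathcal F(M),\mathcal F(N))$ does not depend on $t_*$, since the nodes at or above the largest presentation value can be added to any mapping.

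**Proposition 3.4.** $\ \tfrac13\,d_E(\mathcal F(M),\mathcal F(N))\le d_I^1(M,N)\le d_E(\mathcal F(M),\mathcal F(N))$.

*Proof.* We begin with the upper bound. Two operations on graded trees are realized by steps of 1-length 1.

- To identify two siblings of height $t$, join them by a redundant edge of value $t+1$ and lower its value to $t$.
- To add a leaf of height $t$, attach a pendant edge and vertex of value $t+1$ to its parent, and lower the vertex to $t$.

Take an optimal mapping; it matches the roots. Partition the nodes of both trees into classes as follows. Each matched pair is a class. Two unmatched nodes share a class when they have the same height and their nearest matched ancestors belong to the same pair.

The parents of the members of a class lie in a single class. For an unmatched class this follows from the definition. For a matched pair, the two parents are either matched to each other, or both unmatched with the same nearest matched pair above them. So the classes form a graded tree $Q$.

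We transform $\mathcal F(M)$ into $Q$ by identifying siblings in a common class, from the top down, and then adding the missing classes as leaves, again from the top down. Do the same for $\mathcal F(N)$. Matched classes require no operations. An unmatched class with $a$ nodes of $\mathcal F(M)$ and $b$ nodes of $\mathcal F(N)$ requires $|a-1|+|b-1|\le a+b$ operations. This proves the upper bound.

For the lower bound, fix a chain from $M$ to $N$ and take $t_*$ above all its values. For $\theta\in[0,1)$, define $\mathcal F_\theta$ like $\mathcal F$, but with the points of height $t+\theta$ as the nodes labelled $t$. Then $\mathcal F_\theta(M)\cong\mathcal F(M)$, and likewise for $N$.

Consider first a step $(X,f,g)$ with $g\le f$. Inclusion of sublevel sets induces a map $\varphi\colon\mathcal F_\theta(M_f)\to\mathcal F_\theta(M_g)$ that preserves labels and parents. Match $x$ with $\varphi(x)$ whenever $x$ is alone in its fibre. This is a mapping: if $x,x'$ are matched and $\varphi(x)\le\varphi(x')$, then the ancestor of $x$ at the height of $x'$ lies in the fibre of $x'$, and so equals $x'$.

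With $a_y=|\varphi^{-1}(y)|$, the cost of this mapping is
$$\sum_{y:\,a_y\ne1}(a_y+1)\le3\sum_y|a_y-1|.$$
A component $y$ of $\{g\le t+\theta\}$ contains at least $|a_y-1|$ cells outside $\{f\le t+\theta\}$. For a general step, pass through the monotone function $\min(f,g)$. We obtain
$$d_E(\mathcal F_\theta(M_f),\mathcal F_\theta(M_g))\le3\sum_{\sigma}\#\{t\in\mathbb Z:\min(f,g)(\sigma)\le t+\theta<\max(f,g)(\sigma)\}.$$
The right side has average $3\|f-g\|_1$ over $\theta$. Sum over the chain and then average. ∎

## 4 Approximation algorithms

### 4.1 Selections

The only optimization subroutine we use is bipartite matching, in the following form.

**Definition 4.1** (Selection). Let $A,B$ be forests. A **selection** is a set of pairs $(u_j,v_j)\in A\times B$ with the following property for some $a\ge0$: all $u_j$ and $v_j$ have depth at least $a$, the $u_j$ have distinct ancestors at depth $a$, and so do the $v_j$. A node of $A$ or $B$ is **uncovered** if it is not a descendant of a selected node. For $q\colon A\times B\to\mathbb N\cup\{\infty\}$, put
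$$\operatorname{Sel}_q(A,B)=\min_{\text{selections}}\Big(\#\{\text{uncovered nodes}\}+\sum_jq(u_j,v_j)\Big).$$

The empty selection is allowed. For fixed $a$, the minimum equals $|A|+|B|$ plus the least weight of a partial matching between the nodes of depth $a$. Here the weight of $(x,y)$ is the minimum, over descendants $u$ of $x$ and $v$ of $y$, of $q(u,v)$ minus the numbers of descendants of $u$ in $A$ and of $v$ in $B$. Thus $\operatorname{Sel}_q$ is computable in polynomial time.

The next lemma turns a selection into a mapping, and the one after it goes in the other direction.

**Lemma 4.2.** *Let $\{(u_j,v_j)\}$ be a selection for $F^{>s},G^{>s}$ with $z$ uncovered nodes. Then*
$$d_E(F,G)\le z+d_E(F^{\le s},G^{\le s})+\sum_j\Big(d_E(T_{u_j},T_{v_j})+d_E(T_{u_j}^{\le s},T_{v_j}^{\le s})\Big).$$

*Proof.* Let $P$ consist of the nodes of $F^{\le s}$ below no $u_j$, and define $P'\subseteq G$ similarly. No node of $P$ is an ancestor of any $u_j$, since $|u_j|>s$. So deleting the uncovered nodes from $F$ leaves $P\sqcup\bigsqcup_jT_{u_j}$, and likewise for $G$. Hence
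$$d_E(F,G)\le z+d_E(P,P')+\sum_jd_E(T_{u_j},T_{v_j}).$$
Also $F^{\le s}=P\sqcup\bigsqcup_jT_{u_j}^{\le s}$, and likewise for $G$. Now bound $d_E(P,P')$ by Lemma 3.2. ∎

**Lemma 4.3.** *Let $A,B$ have at most $K$ leaves each, and let $\mu$ be a mapping between them of cost $\Delta$. Then some subset of $\mu$ is a selection with at most $16K^2\Delta$ uncovered nodes.*

*Proof.* If $\Delta=0$, select the pairs of roots. Suppose $\Delta\ge1$. Together, $A$ and $B$ have fewer than $4K$ nodes whose number of children differs from 1. So for some $a\in\{0,2\Delta,\dots,(4K-1)2\Delta\}$, no such node has depth in $[a,a+2\Delta)$. Each node of depth $a$ then begins an unbranched path down to depth $a+2\Delta$.

Call a pair of $\mu$ *deep* if both its nodes have depth at least $a$. Partners have equally many matched ancestors, so their depths differ by at most $\Delta$. On each of our paths, one of the $\Delta+1$ nodes with depth in $[a+\Delta,a+2\Delta]$ is matched, and its pair is deep.

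Select the maximal deep pairs. Each node of depth $a$ has exactly one selected descendant, and that descendant lies on its path. So this is a selection, and every uncovered node has depth less than $a+2\Delta\le8K\Delta$. Each forest has at most $K$ nodes at any depth, which gives the bound. ∎

### 4.2 Approximating the edit distance

Fix input forests $\mathbf F,\mathbf G$ with $n$ nodes in total, and a parameter $K=2^\kappa$ with $\kappa\ge1$ an integer. In this subsection, sizes and subtrees $T_u$ refer to the input forests.

For a node $u$ and a proper descendant $u'$, let $H(u,u')$ be the set of descendants of $u$ that are incomparable with $u'$. Let $b(u,u')$ be the number of nodes strictly between $u$ and $u'$. We also allow a dummy symbol $u'=\bot$, with $H(u,\bot)=T_u\setminus\{u\}$, $b(u,\bot)=0$ and $T_\bot=\emptyset$.

A **piece** is a forest of the form $\mathbf F^{\le s}$, $\mathbf G^{\le s}$ or $H(u,u')^{\le s}$. There are $O(n^3)$ pieces. Each is closed under taking descendants, and a truncation of a piece is a piece.

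**Definition 4.4.** An **$(s,\rho)$-table** lists an integer $E(F,G)$ with
$$d_E(F,G)\le E(F,G)\le\rho\,d_E(F,G)$$
for all pieces $F\subseteq\mathbf F$ and $G\subseteq\mathbf G$ whose nodes have size at most $s$.

Counting labels gives a $(1,1)$-table. Suppose we have an $(s,\rho)$-table $E$. We extend it to size $Ks$, first for single trees and then for forests.

For $u\in\mathbf F$ and $v\in\mathbf G$ with sizes in $(s,Ks]$, put $q(u,v)=\infty$ if their labels differ. Otherwise put
$$q(u,v)=\min_{(u',v')}\Big(q(u',v')+b(u,u')+b(v,v')+2E(H^{\le s},J^{\le s})+\operatorname{Sel}_q(H^{>s},J^{>s})\Big),\tag{1}$$
where $H=H(u,u')$ and $J=H(v,v')$. The minimum runs over pairs of proper descendants of size greater than $s$, and over $(\bot,\bot)$, with $q(\bot,\bot)=0$. The right side uses $q$ only on proper descendants of $u$ and $v$. So all values of $q$ can be computed in polynomial time.

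**Lemma 4.5** (Single trees). *Let $\beta=16K^2+2\rho$.*

*(i) $d_E(T_u,T_v)+d_E(T_u^{\le s},T_v^{\le s})\le q(u,v)$.*

*(ii) If a mapping from $T_u$ to $T_v$ of cost $\Delta$ contains $(u,v)$, then $q(u,v)\le3\kappa\beta\Delta$.*

*Proof.* (i) We induct on $|u|$, and may assume that the labels agree. Take a minimizer in (1). By Lemma 4.2 and induction,
$$d_E(H,J)\le E(H^{\le s},J^{\le s})+\operatorname{Sel}_q(H^{>s},J^{>s}).$$
Matching $u$ with $v$ gives
$$d_E(T_u,T_v)\le b(u,u')+b(v,v')+d_E(T_{u'},T_{v'})+d_E(H,J).$$
Since $T_u^{\le s}=T_{u'}^{\le s}\sqcup H^{\le s}$, and likewise for $v$,
$$d_E(T_u^{\le s},T_v^{\le s})\le d_E(T_{u'}^{\le s},T_{v'}^{\le s})+E(H^{\le s},J^{\le s}).$$
Combine these inequalities and apply the induction hypothesis to $(u',v')$.

(ii) Put $\lambda(u)=\lceil\log(|u|/s)\rceil$, so that $1\le\lambda(u)\le\kappa$. By Lemma 3.3, it is enough to prove
$$q(u,v)\le\beta\,\lambda(u)\operatorname{cost}(\mu)$$
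for mappings $\mu$ that contain $(u,v)$ and have no pair crossing $s$. Again we induct on $|u|$.

Among the pairs of $\mu$ other than $(u,v)$ with sizes greater than $s$, choose $(u',v')$ with $|u'|$ largest. Take $(\bot,\bot)$ if there is none. The nodes strictly between $u$ and $u'$ are unmatched, and hence so are those strictly between $v$ and $v'$. Moreover, $\mu$ restricts to mappings
$$T_{u'}\to T_{v'},\qquad H^{\le s}\to J^{\le s},\qquad H^{>s}\to J^{>s}.$$
Call their costs $\Delta'$, $\Delta_-$ and $\Delta_+$. With $b=b(u,u')+b(v,v')$, we have
$$\operatorname{cost}(\mu)=b+\Delta'+\Delta_-+\Delta_+.$$

The leaves of $H^{>s}$ have disjoint subtrees of size greater than $s$ inside $T_u$, so there are at most $K$ of them. The same holds for $J^{>s}$. Lemma 4.3 gives a selection $\{(u_j,v_j)\}\subseteq\mu$ with at most $16K^2\Delta_+$ uncovered nodes. It is empty if $u'=\bot$.

Each $T_{u_j}$ is disjoint from $T_{u'}$ and no larger than it. Thus $|u_j|\le|u|/2$, and $\lambda(u_j)\le\lambda(u)-1$. The restrictions $T_{u_j}\to T_{v_j}$ of $\mu$ have total cost at most $\Delta_-+\Delta_+$. By (1) and induction,
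$$q(u,v)\le\beta\lambda(u)\Delta'+b+2\rho\Delta_-+16K^2\Delta_++\beta(\lambda(u)-1)(\Delta_-+\Delta_+).$$
This is at most $\beta\lambda(u)\operatorname{cost}(\mu)$. ∎

**Lemma 4.6** (Forests). *From an $(s,\rho)$-table one can compute a $(Ks,\,2\rho+54\kappa^2\beta)$-table in polynomial time.*

*Proof.* Let $F,G$ be pieces whose nodes have size at most $Ks$. For $t\in\{s,2s,4s,\dots,Ks/2\}$, let $A_t\subseteq F$ and $B_t\subseteq G$ consist of the nodes with size in $(t,2t]$. Define
$$E'(F,G)=E(F^{\le s},G^{\le s})+3\sum_t\operatorname{Sel}_q(A_t,B_t).$$

Apply Lemma 4.2 to $F^{\le2t},G^{\le2t}$ with threshold $t$. By Lemmas 3.3 and 4.5(i), the $j$-th summand there is at most $3q(u_j,v_j)$. Hence
$$d_E(F^{\le2t},G^{\le2t})\le d_E(F^{\le t},G^{\le t})+3\operatorname{Sel}_q(A_t,B_t).$$
Summing over $t$ gives $d_E(F,G)\le E'(F,G)$.

Conversely, two applications of Lemma 3.3 give a mapping from $F^{\le2t}$ to $G^{\le2t}$ of cost at most $6\,d_E(F,G)$ with no pair crossing $t$. A tree with at most $2t$ nodes cannot contain two incomparable nodes of size greater than $t$. So $A_t$ and $B_t$ are disjoint unions of paths.

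The maximal pairs of the mapping in $A_t\times B_t$ therefore form a selection, with $a=0$. Its uncovered nodes are unmatched and lie outside the selected subtrees. Lemma 4.5(ii) gives
$$\operatorname{Sel}_q(A_t,B_t)\le18\kappa\beta\,d_E(F,G).$$
There are $\kappa$ values of $t$, and $E(F^{\le s},G^{\le s})\le2\rho\,d_E(F,G)$ by Lemma 3.3. ∎

*Proof of the upper bound in Theorem 1.4.* The new ratio in Lemma 4.6 is at most $110\kappa^2\rho+864\kappa^2K^2$. By induction, $i$ rounds produce a $(K^i,\,K^2(1000\kappa^2)^i)$-table. All rounds use the same polynomial-size family of pieces, so the total time is polynomial.

After $\lceil(\log n)/\kappa\rceil$ rounds, the table contains the pair $(\mathbf F,\mathbf G)$. The logarithm of its ratio is at most
$$2\kappa+\Big(\frac{\log n}{\kappa}+1\Big)(10+2\log\kappa).$$
Take $\kappa=\lceil\sqrt{\log n\log\log n}\,\rceil$. ∎

*Proof of Theorem 1.2(i).* For integer heights bounded by a polynomial in $n$, apply this algorithm to $\mathcal F(M),\mathcal F(N)$ and use Proposition 3.4. Appendix A handles arbitrary rational heights by rounding. ∎

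### 4.3 Comparison of the presentation distances

A chain may pass through trees with far more than $n$ leaves, so Hölder's inequality does not directly compare $d_I^1$ with $d_I^p$. We first remove the short branches along the chain.

**Proposition 4.7.** *For $p\in[1,\infty)$ and merge trees $M,N$ with $n$ leaves in total,*
$$d_I^p(M,N)\le d_I^1(M,N)\le20\,n^{1-1/p}\,d_I^p(M,N).$$

*Proof.* Only the second inequality needs proof, and we may assume $M\not\cong N$. Take a chain of ordered steps of $p$-length $\ell>0$, and put $\delta=2\ell n^{-1/p}$.

Every tree $Q$ on the chain has at most $2n$ bars longer than $\delta$. Indeed, Theorem 1.1(ii) gives a matching of $\mathcal B(Q)$ with $\mathcal B(M)$ of cost at most $\ell$. At most $n$ bars of $Q$ are matched. Each unmatched bar longer than $\delta$ contributes at least $(\delta/2)^p=\ell^p/n$ to the $p$-th power of the cost.

Define a merge tree $Q^\delta$ by letting $Q^\delta(t)$ be the image of $Q(t-\delta)\to Q(t)$. We convert each step $(X,f,g)$ into a step from $(M_f)^\delta$ to $(M_g)^\delta$.

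Insert the cells of $X$ in order, and discard each edge that closes a cycle. If an edge joins two components whose first vertices are $u$ and $v$, with $u$ earlier, reattach it to $u$ and $v$. Call this edge $\tau_v$, and call $u$ the parent of $v$. Neither merge tree changes, and $X$ becomes a rooted tree. By the elder rule, the finite bars of $M_f$ are the nonempty intervals $[f(v),f(\tau_v))$, and likewise for $g$. If $w$ is a child of a nonroot vertex $v$, then $v,w,\tau_w,\tau_v$ occur in this order.

Set
$$f^\delta(v)=f(v)+\delta,\qquad f^\delta(\tau_v)=\max\{f(\tau_v),f(v)+\delta\}.$$
Then $\{f^\delta\le t\}$ is the subgraph of $\{f\le t\}$ induced on the vertices with $f(v)\le t-\delta$. These vertices span a subtree of $X$, so $f^\delta$ presents $(M_f)^\delta$. Define $g^\delta$ in the same way.

Call a nonroot vertex $v$ *short* if both $f(\tau_v)-f(v)$ and $g(\tau_v)-g(v)$ are at most $\delta$. Children of short vertices are short. A short $v$ has the same value as $\tau_v$ under $f^\delta$, and also under $g^\delta$. So we may remove the short vertices and their edges, children first, without changing either merge tree.

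The remaining graph $Y$ has at most $4n$ vertices and $8n$ cells. Therefore
$$\|(f^\delta-g^\delta)|_Y\|_1\le2\|(f-g)|_Y\|_1\le16\,n^{1-1/p}\|f-g\|_p.$$
Summing gives $d_I^1(M^\delta,N^\delta)\le16n^{1-1/p}\ell$.

Finally, $f\le f^\delta\le f+\delta$. Applying the construction to presentations of $M$ and $N$ with one vertex per leaf gives
$$d_I^1(M,M^\delta)+d_I^1(N,N^\delta)\le2n\delta=4n^{1-1/p}\ell.$$
The triangle inequality finishes the proof. ∎

Theorem 1.2(i) and Proposition 4.7 together prove Theorem 1.3(i).

## 5 Hardness of approximation

### 5.1 The case $p=1$

We use the hardness of Max-Cut [3, 15] in the following form. There is $\eta>0$, with $1/\eta\ge4$ an integer, such that it is NP-hard to distinguish these cases for a simple graph $\Gamma$ with $m$ edges and an integer $0\le k\le m$:

- **Yes:** some bipartition of the vertices leaves at most $k$ edges uncut.
- **No:** every bipartition leaves at least $k+4\eta m$ edges uncut.

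After discarding isolated vertices and isolated edges, $\Gamma$ has at most $2m$ vertices, and distinct vertices have distinct nonempty sets of incident edges. Fix such an instance.

In this subsection each node is labelled by minus its depth, so all trees are graded. For a forest $F$, let $I_L(F)$ be the tree obtained by hanging $F$ below a path of $L$ nodes, which we call the **stem**. Note that $d_E(I_L(F),I_L(G))=d_E(F,G)$.

**Definition 5.1.** An **encoding** of $(\Gamma,k)$ consists of trees $A,B$ and integers $1\le y\le D$ such that $d_E(A,B)\le y$ in the Yes case and $d_E(A,B)\ge D$ in the No case. Its **gap** is $D/y$, and its **size** is $|A|+|B|+D$.

**Example 5.2.** Paths with one and two nodes, with $y=D=1$, form an encoding of gap 1.

**Lemma 5.3** (Amplification). *From an encoding of gap $g$ and size $S$, one can construct, in time polynomial in $m$ and $S$, an encoding with gap in $[(1+\eta/2)g,\,2g]$ and size $O((mg)^8S)$.*

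*Proof.* Let $R$ be the least multiple of $6/\eta$ that is at least $9mg/\eta^2$. In particular $R$ is even. Define the integers
$$w=\eta Ry/3,\qquad y'=R(m+k+\eta m)\,y,\qquad D'=R(m+k+3\eta m)\,D,$$
and put $L=D'+|A|+|B|$. The quotient $D'/y'$ lies in the stated range. Since $D'\le3RmD$,
$$D'/w\le9mg/\eta\le\eta R.\tag{2}$$

*Construction.* A *colour* is a pair $(r,e)$, where $1\le r\le R$ and $e$ is an edge of $\Gamma$. Number the colours $1,\dots,Rm$. The two *items* of colour $c$ are
$$Z_c^0=I_{cL}(A),\qquad Z_c^1=I_{cL}(B).$$
A *bundle* is a disjoint union of items.

For a vertex $i$ of $\Gamma$ and $0\le j\le R$, the bundle $P_{i,j}$ has one item of each colour $c=(r,e)$ with $i\in e$. This item is $Z_c^1$ if $r\le j$, and $Z_c^0$ otherwise. The bundle $P_*$ has one copy of each of $Z_c^0$ and $Z_c^1$ for every $c$. Put
$$A'=I_1\Big(\bigsqcup_{i,\ j\text{ even}}I_w(P_{i,j})\Big),\qquad B'=I_1\Big(I_w(P_*)\sqcup\bigsqcup_{i,\ j\text{ odd}}I_w(P_{i,j})\Big).$$
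We call the subtrees $I_w(\cdot)$ *blocks*.

There are $O(Rm)$ blocks, each with $O(Rm)$ items, and each item has $O(RmL)$ nodes. Also $L=O(RmS)$, $w\le RS$ and $R=O(mg)$. This gives the bounds on size and time. It remains to show that $(A',B',y',D')$ is an encoding.

*The Yes case.* Let $x_i\in\{0,1\}$ describe a bipartition with at most $k$ uncut edges. For each $i$, set aside the block with $j=Rx_i$, and pair the other $R$ blocks consecutively. Each pair has one block in each tree, and its two bundles differ in $\deg(i)$ items. The pairs can thus be mapped at total cost at most
$$\sum_i\frac R2\deg(i)\,y=Rmy.$$

Leave unmatched the stems of the blocks set aside, and the stem above $P_*$. This costs at most $3mw=\eta Rmy$. For each colour $c=(r,\{i,i'\})$, the remaining items are $Z_c^{x_i},Z_c^{x_{i'}}$ in $A'$ and $Z_c^0,Z_c^1$ in $B'$. These can be mapped at cost 0 if the edge is cut, and at cost at most $y$ otherwise. Matching the two roots as well, we get $d_E(A',B')\le y'$.

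*The No case.* We first prove the following claim.

> If two bundles are at distance less than $D'$, then they have equally many items of each colour. Moreover, their distance is at least $D$ times the number of colours $c$ for which they contain different numbers of copies of $Z_c^1$.

Since $L\ge D'$, an optimal mapping matches every node at some depth less than $L$. Each item has exactly one node at that depth, and this node is comparable with every node of the item. So the mapping pairs off the items and decomposes into mappings between paired items. Items of different colours differ in cardinality by at least $D'$, so paired items have the same colour. Each pair consisting of $Z_c^0$ and $Z_c^1$ costs at least $d_E(A,B)\ge D$. The claim follows.

Now suppose that a mapping from $A'$ to $B'$ has cost less than $D'$. By (2), at one of the $w$ depths occupied by the block stems, at most $\eta R$ nodes are unmatched. The matched nodes at that depth pair off some of the blocks. Call the other blocks *free*; there are at most $\eta R$ of them.

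The mapping restricts to a mapping between the bundles of each pair of blocks. It also restricts to a mapping between the union of the free bundles of $A'$ and the union of those of $B'$. These restrictions involve disjoint sets of nodes, and the claim applies to each.

Comparing colours shows that $P_*$ is free, and that $P_{i,j}$ can be paired only with some $P_{i,j'}$. Here $j'\ne j$, so the pair costs at least $\deg(i)D$. Summing over the paired blocks of $B'$, and using $\deg(i)\le m$, we find that the pairs cost at least
$$(Rm-\eta Rm)\,D.\tag{3}$$

Next fix $r$. Let $z_i$ be the number of free bundles $P_{i,j}$ with $j\ge r$, counted in both trees. For $c=(r,\{i,i'\})$, the free bundles of the two trees together contain $z_i+z_{i'}+1$ copies of $Z_c^1$. If $z_i\equiv z_{i'}\pmod2$, this total is odd, so the two sides have different numbers of copies.

The parities of the $z_i$ define a bipartition of $\Gamma$, so this happens for at least $k+4\eta m$ edges. As this holds for each $r$, the free bundles cost at least $R(k+4\eta m)D$. Adding (3) gives a total cost of at least $D'$, a contradiction. ∎

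*Proof of Theorem 1.2(ii) and the lower bounds in Theorem 1.4.* Apply Lemma 5.3 $h$ times to Example 5.2. The resulting encoding has gap at least $(1+\eta/2)^h$. Its size and construction time are $(2^hm)^{O(h)}$. Its trees are graded, so Proposition 3.4 transfers the gap to $d_I^1$, losing a factor of 3. The corresponding merge trees have no more leaves than the graded trees have nodes.

Taking $h$ constant proves NP-hardness for every constant ratio. Now take $h=\lceil\log m\rceil$. Then $n\le2^{Ch^2}=m^{O(\log m)}$ for a constant $C$. For small enough $c>0$ and all large $m$,
$$2^{c\sqrt{\log n}}\le2^{c\sqrt C\,h}<\tfrac13(1+\eta/2)^h.$$
A polynomial-time algorithm with this ratio would therefore decide the Max-Cut gap problem in time $m^{O(\log m)}$. ∎

### 5.2 The case $1<p<\infty$

For $p>1$, many small simultaneous changes cost much less than their sum. We use this to obtain a polynomial gap in a single round.

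Call a merge tree **$w$-tiered** if its leaves have negative heights and are partitioned into **blocks**, so that two leaves merge at height 0 when they share a block, and at height $3w$ otherwise.

**Lemma 5.4** (Few blocks change). *Let $M,N$ be $w$-tiered, each with $\ell$ leaves, all of height at most $-2\Delta$. If $d_I^p(M,N)<\Delta$, then there is a bijection $\pi$ from the leaves of $M$ to those of $N$ such that*

*(i) $\pi$ raises heights by at most $\Delta$;*

*(ii) all but at most $3(\Delta/w)^p$ of the blocks of $M$ and $N$ correspond under $\pi$ to blocks of the other tree.*

*Proof.* Take a chain of ordered steps $(X_i,f_i,g_i)$ of $p$-length less than $\Delta$, passing through $M=Q_0,Q_1,\dots,Q_J=N$. The numbers $\epsilon_i=\|f_i-g_i\|_\infty$ sum to less than $\Delta$.

We follow each leaf $\lambda=\lambda_0$ of $M$ along the chain. The point $\lambda_{i-1}$ of $Q_{i-1}$ is a component of a sublevel set of $f_i$. Choose a vertex $v_i(\lambda)$ in it. Let $\lambda_i$ be the point of $Q_i$ represented by this vertex at height $g_i(v_i(\lambda))$. Step $i$ raises the height by at most $\epsilon_i$, so all these points stay below $-\Delta$.

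For $t\ge-\Delta$, let $\Pi_i(t)$ be the partition of the leaves of $M$ by the image of $\lambda_i$ in $Q_i(t)$. Then $\Pi_{i-1}(t)$ and $\Pi_i(t)$ record the components of the vertices $v_i(\lambda)$ in $\{f_i\le t\}$ and in $\{g_i\le t\}$, respectively. Thus $\Pi_i(t)$ refines $\Pi_{i-1}(t+\epsilon_i)$.

Since $\Pi_0(t)$ is discrete for $t<0$, every $\Pi_i(-\Delta)$ is discrete. So the points $\lambda_J$ lie above distinct leaves of $N$. This defines $\pi$ and proves (i).

For $1\le j<\ell$, let $\theta_j^i$ be the least $t$ at which $\Pi_i(t)$ has at most $\ell-j$ classes. Insert the cells of $X_i$ in order. Exactly $\ell-1$ edges $\tau_1,\dots,\tau_{\ell-1}$ join two components that both contain a vertex $v_i(\lambda)$. Listed in order, they satisfy
$$\theta_j^{i-1}=f_i(\tau_j),\qquad\theta_j^i=g_i(\tau_j).$$
By Minkowski's inequality, the variations $V_j=\sum_i|\theta_j^i-\theta_j^{i-1}|$ satisfy $\sum_jV_j^p\le\Delta^p$. Moreover, $\Pi_{i-1}(t)$ and $\Pi_i(t)$ differ by one binary merge or split for each $j$ such that exactly one of $\theta_j^{i-1},\theta_j^i$ is at most $t$.

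Choose $t$ uniformly in $(w,2w)$. Since $\theta_j^0\in\{0,3w\}$, only indices with $V_j\ge w$ can contribute a merge or split. The expected number of these operations along the chain is at most
$$\sum_{j:\,V_j\ge w}V_j/w\le\sum_j(V_j/w)^p\le(\Delta/w)^p.$$
Each operation removes or creates three classes in total. The classes of $\Pi_0(t)$ are the blocks of $M$, and those of $\Pi_J(t)$ are the preimages of the blocks of $N$. This proves (ii). ∎

Our source of hardness is the following result; see also the account in [8].

**Theorem 5.5** ([13, Chapter 7, Corollary 15]). *Given a linear system over $\mathbb F_2$ in $N$ unknowns and an integer $k_0\ge1$, it is NP-hard, under deterministic reductions, to distinguish whether some solution has Hamming weight at most $k_0$, or no solution has weight at most $N^{1/200}k_0$.*

**Lemma 5.6.** *Consider inputs consisting of integers $1\le k\le U\le m$ in unary, with $U\ge m^{1/1000}k$, and a matrix $A$ and vector $b$ with entries in $\{-1,0,1\}$, where $A$ has at most $m$ rows and at most $m$ columns. It is NP-hard to distinguish the following cases.*

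- ***Yes:** $Ax=b$ for some $0/1$ vector $x$ with $\|x\|_1\le k$.*
- ***No:** no integer vector $x$ with $\|x\|_1\le U$ satisfies $Ax\le b$.*

*Proof.* In Theorem 5.5 we may assume that $N$ is large, that $k_0\le N$, and that there are at most $N$ equations. Read the equations over $\mathbb Z$. From the left side of each, subtract $\sum_{j=1}^N(y_j+y_j')$, using new unknowns constrained by $y_j=y_j'$. Add $N-1$ copies of each original unknown, constrained to equal it. Finally, add the negative of every equation, so that $Ax\le b$ implies $Ax=b$.

A binary solution of weight at most $k_0$ gives a $0/1$ solution of weight at most $k:=2Nk_0$. An integer solution of norm at most $U:=\lfloor N^{1+1/200}k_0\rfloor$ reduces modulo 2 to a binary solution of weight at most $U/N$. Take $m=N^3$. ∎

*Proof of Theorem 1.3(ii).* Take an instance from Lemma 5.6, and put
$$w=(12m^5)^{\lceil1/(p-1)\rceil},\qquad\Delta=w\,(U/3)^{1/p}.$$
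Let $R$ and $L$ be the least odd integers exceeding $U$ and $(U+1)Uw$, respectively. Then
$$(U+1)\Delta<L,\qquad m^2RL\le12m^5w\le w^p.\tag{4}$$

*Construction.* We use one colour $(r,e)$ for each $1\le r\le R$ and each row $e$ of $A$. We also use one *tag* colour for each column, and one further tag colour $*$. Number all colours $1,2,\dots$. A leaf of colour $c$ and *offset* $z\in[0,L]$ has height $-3cL+z$. Leaves of tag colours have offset 0. Below, square brackets denote indicators.

For each column $i$ and $0\le j\le RL$, the block $(i,j)$ has one leaf with the tag of $i$. It also has one leaf of each colour $(r,e)$, with offset
$$L\,[A_{ei}=-1]+A_{ei}\min\{L,\max\{0,\,j-(r-1)L\}\}.$$
The blocks with $j$ even belong to $M$, and those with $j$ odd to $N$.

Each tree also has a *target* block, with one leaf of colour $*$ and one of each colour $(r,e)$. The latter leaf has offset $L\,[b_e=1]$ in $M$ and $L\,[b_e=-1]$ in $N$. Let $M,N$ be the $w$-tiered trees with these blocks. Since $RL$ is odd, they have equally many leaves of each colour.

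*The Yes case.* If $x_i=0$, pair all blocks $(i,j)$ consecutively. If $x_i=1$, set aside $(i,0)$ and $(i,RL)$, and pair the others consecutively.

In each tree, unite the blocks set aside with the target block, by lowering at most $k$ redundant edges from $3w$ to 0. This is a step of $p$-length at most $3wk^{1/p}$ for each tree. The two united blocks have equally many leaves of each colour. Their offsets lie in $\{0,L\}$, and in each colour the two sums of offsets agree because $Ax=b$. So the united blocks have the same multiset of leaf heights.

There are at most $mRL$ pairs of other blocks. The blocks in a pair differ by 1 in the heights of at most $m$ leaves, and agree elsewhere. One step corrects all these differences, and by (4) its $p$-length is at most $w$. Hence $d_I^p(M,N)\le7wk^{1/p}$.

*The No case.* Suppose that $d_I^p(M,N)<\Delta$, and take $\pi$ from Lemma 5.4. Since $\Delta<L$, the bijection $\pi$ never decreases the number of a leaf's colour. The colour counts of the two trees agree, so $\pi$ preserves colours.

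Call a block $(i,j)$ *free* if it does not correspond under $\pi$ to a block of the other tree. There are at most $U$ free blocks. Corresponding blocks have the same tag, so for each $i$ the two trees have equally many free blocks. Let the *pool* of a tree be the union of its free blocks and its target. Then $\pi$ maps the pool of $M$ onto the pool of $N$.

Since $R>U$, there is $r\in\{1,\dots,R\}$ such that no free block has $(r-1)L<j<rL$. Let $x_i$ be the number of free blocks $(i,j)$ with $j\ge rL$ in $N$, minus the corresponding number in $M$. Then $\|x\|_1\le U$.

In colour $(r,e)$, the sum of offsets in the pool of $N$ minus the sum in the pool of $M$ equals $L(Ax-b)_e$. By Lemma 5.4(i) and (4), this difference is at most $(U+1)\Delta<L$. Hence $Ax\le b$, a contradiction. So $d_I^p(M,N)\ge\Delta$.

The ratio between the two cases is at least $\frac17(U/3k)^{1/p}\ge m^{1/(1000p)}/21$. The number of leaves is $n\le m^{O(1)}w\le m^{Cp/(p-1)}$ for an absolute constant $C$. For large $m$, the ratio therefore exceeds $n^{c(p-1)/p^2}$ with $c=1/(2000C)$. ∎

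## References

1. P. K. Agarwal, K. Fox, A. Nath, A. Sidiropoulos, and Y. Wang. Computing the Gromov–Hausdorff distance for metric trees. *ACM Transactions on Algorithms*, 14(2), 2018.
2. T. Akutsu, D. Fukagawa, M. M. Halldórsson, A. Takasu, and K. Tanaka. Approximation and parameterized algorithms for common subtrees and edit distance between unordered trees. *Theoretical Computer Science*, 470, 2013.
3. S. Arora, C. Lund, R. Motwani, M. Sudan, and M. Szegedy. Proof verification and the hardness of approximation problems. *Journal of the ACM*, 45(3), 1998.
4. H. B. Bjerkevik and M. B. Botnan. Computing $p$-presentation distances is hard. arXiv:2403.07200, 2024.
5. H. B. Bjerkevik and M. Lesnick. $\ell^p$-distances on multiparameter persistence modules. arXiv:2106.13589, 2021.
6. R. Cardona, J. Curry, T. Lam, and M. Lesnick. The universal $\ell^p$-metric on merge trees. *Symposium on Computational Geometry*, 2022. arXiv:2112.12165.
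7. E. Farahbakhsh Touli and Y. Wang. FPT-algorithms for computing Gromov–Hausdorff and interleaving distances between trees. *European Symposium on Algorithms*, 2019.
8. S. Gao. Mathematics and efficiency of Song's CVP hardness reduction. arXiv:2610.39211, 2026.
9. A. M. Garsia and S. C. Milne. A Rogers–Ramanujan bijection. *Journal of Combinatorial Theory, Series A*, 31, 1981.
10. D. Karger, R. Motwani, and G. D. S. Ramkumar. On approximating the longest path in a graph. *Algorithmica*, 18, 1997.
11. P. N. Klein. Computing the edit-distance between unrooted ordered trees. *European Symposium on Algorithms*, 1998.
12. D. Morozov, K. Beketayev, and G. Weber. Interleaving distance between merge trees. *Topology-Based Methods in Visualization*, 2013.
13. OpenAI. *Ten Advances in Mathematics and Theoretical Computer Science*, Chapter 7: Closest vector problem. Report, 2026.
14. R. Ostrovsky and Y. Rabani. Low distortion embeddings for edit distance. *Journal of the ACM*, 54(5), 2007.
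15. C. H. Papadimitriou and M. Yannakakis. Optimization, approximation, and complexity classes. *Journal of Computer and System Sciences*, 43(3), 1991.
16. M. Pont, J. Vidal, J. Delon, and J. Tierny. Wasserstein distances, geodesics and barycenters of merge trees. *IEEE Transactions on Visualization and Computer Graphics*, 28(1), 2021.
17. P. Skraba and K. Turner. Wasserstein stability for persistence diagrams. arXiv:2006.16824.
18. R. Sridharamurthy, T. B. Masood, A. Kamakshidasan, and V. Natarajan. Edit distance between merge trees. *IEEE Transactions on Visualization and Computer Graphics*, 26(3), 2020.
19. K.-C. Tai. The tree-to-tree correction problem. *Journal of the ACM*, 26(3), 1979.
20. K. Zhang and T. Jiang. Some MAX SNP-hard results concerning unordered labeled trees. *Information Processing Letters*, 49, 1994.
21. K. Zhang, R. Statman, and D. Shasha. On the editing distance between unordered labeled trees. *Information Processing Letters*, 42, 1992.

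## A Supplement to the proof of Theorem 1.2(i)

We treat arbitrary rational heights. After translating and scaling, the presentation values are integers in $[0,W]$, where $\log W$ is polynomial in the input length. Put $d=d_I^1(M,N)$. If $M\cong N$, which is a test of labelled tree isomorphism, return 0. Otherwise, Proposition 3.4 gives $1/3\le d\le nW$.

Let $\rho(S)$ be a nondecreasing bound of the form $2^{O(\sqrt{\log S\log\log S})}$ for the ratio achieved in Section 4.2 on $S$ nodes. Choose $\Lambda=Cn^2$, with the constant $C$ large enough that $\rho:=\rho(2n^2\Lambda)$ satisfies $9n\rho<\Lambda$.

For each power of two $\delta\in[1/(3n),2W]$, replace every presentation value $t$ by $\lfloor t/\delta\rfloor$. Call the resulting trees $M_\delta,N_\delta$. The two presentations have fewer than $2n$ cells in total, so
$$\big|\delta\,d_I^1(M_\delta,N_\delta)-d\big|\le2n\delta.\tag{5}$$

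The rounded values divide the levels of $\mathcal F(M_\delta)$ and $\mathcal F(N_\delta)$ into at most $2n$ runs of consecutive integers. Within a run, both trees consist of disjoint paths spanning the run. From each run with more than $\Lambda$ levels, keep only the first $\Lambda$ levels. The resulting forests $F',G'$ have at most $2n^2\Lambda$ nodes in total, and can be built directly in polynomial time.

Restricting mappings shows that
$$d_E(F',G')\le d_E(\mathcal F(M_\delta),\mathcal F(N_\delta)).$$
Equality holds if the left side is less than $\Lambda$. In that case, an optimal mapping matches every node on some level of each shortened run, and so pairs off the paths of that run. All nodes on one such path are comparable with exactly the same nodes. The pairing therefore extends the mapping over the omitted levels at no cost.

Run the algorithm of Section 4.2 on $F',G'$, and let $E$ be its output. If $E<\Lambda$, record $\delta(E+2n)$. By the preceding paragraph, Proposition 3.4 and (5), every recorded value is at least $d$.

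One of the values of $\delta$ lies in $[d/n,2d/n]$. For this value, Proposition 3.4 and (5) give
$$d_E(F',G')\le3(d/\delta+2n)\le9n.$$
Hence $E\le9n\rho<\Lambda$, and the recorded value is at most $22\rho d$. The least recorded value thus approximates $d$ within $22\rho=2^{O(\sqrt{\log n\log\log n})}$. ∎
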